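\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\gep}{\varepsilon}
\newcommand{\Tm}{T_{\rm mix}}
\newcommand{\Ts}{T_{\rm sep}}
\newcommand{\lip}[1]{\|#1\|_{\rm Lip}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dd}{\,\mathrm d}

\title[A Harnack inequality for lozenge tilings]{A Harnack Inequality for Lozenge Tiling Dynamics in Arbitrary Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Luby--Randall--Sinclair dynamics on lozenge tilings, a two-dimensional version of the exclusion process, with arbitrary boundary conditions. We prove a pointwise gradient estimate of Li--Yau type: in a domain of diameter $L$, after time $5L^2$, adding one cube changes the logarithm of any positive solution of the heat equation by at most $1/L$, and this bound then decays exponentially. In every domain we deduce a logarithmic Sobolev inequality with constant of the optimal order $L^2$, and a mixing window $O(L^2\log(k+1))$, where $k$ is the number of level lines. For the tilings which encode the tableaux of an arbitrary skew shape, we determine the total variation, separation and uniform mixing times up to $O(L^2)$.
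\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The simple exclusion process in dimension one can be drawn as a lattice path whose corners flip at rate one. A stack of such paths which are not allowed to touch is a discrete surface, or equivalently a tiling by lozenges. Dynamics on these surfaces serve both as models for the motion of a phase boundary and as sampling algorithms. The way a single path reaches equilibrium is known in great detail. Much less is known for surfaces, and the finer results rest on equilibrium estimates which are only available for particular boundary conditions.

The purpose of this paper is to prove a regularity estimate which holds for all boundary conditions, for all initial data and at every configuration, and to use it in place of these equilibrium estimates.

\subsection{The process}

Fix $N\ge2$ and $k\ge1$. A \emph{configuration} is a family $\xi=(\xi_1,\dots,\xi_k)$ of paths $\xi_i:\{0,\dots,N\}\to\frac12\mathbb Z$ such that
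\[
\xi_i(x+1)-\xi_i(x)=\pm\tfrac12,\qquad \xi_{i+1}(x)-\xi_i(x)\in\{1,2,\dots\}.
\]
Drawing a lozenge along each step, and a lozenge of the third kind on each vacant site, produces a tiling. We prescribe the endpoints $\xi_i(0)$, $\xi_i(N)$ and let $\Xi$ be the resulting set of configurations. It is ordered pointwise and is stable under pointwise minimum and maximum. We write $\vee$ and $\wedge$ for its lowest and highest elements.

A \emph{domain} is a set of the form
\[
\Omega=\{\xi\in\Xi \ | \ \xi^-\le\xi\le\xi^+\},
\]
where $\xi^-\le\xi^+$ are two distinct elements of $\Xi$. Thus each path may have its own floor and ceiling, and any part of the tiling may be frozen. When $\Omega=\Xi$ we say that \emph{there are no walls}. In that case, listing the up-steps of each path identifies $\Omega$ with the semistandard tableaux of a skew shape with entries at most $N$. The hexagon with sides $a,b,c$ is the special case $N=a+b$, $k=c$, with both families of endpoints on consecutive sites and $a$ up-steps in each path.

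After a vertical translation, we assume that $\min\xi_1^-=0$, and we set
\[
R:=\max\xi^+_k,\qquad L:=N+R,\qquad V:=\sum_{i,x}\big(\xi_i^+(x)-\xi_i^-(x)\big),\qquad M:=V/L .
\]
These are the height, the diameter, the volume and the normalized volume of the domain.

The dynamics of Luby, Randall and Sinclair \cite{LRS} is defined as follows. Suppose that $\xi_i$ has a local minimum at $x\in\{1,\dots,N-1\}$, and let $r\ge1$ be minimal such that the site $\xi_i(x)+r$ of column $x$ is vacant. The paths $i,\dots,i+r-1$ then all have a local minimum at $x$. They form a \emph{tower}, and at rate $1/r$ they are all raised by one at $x$. We say that this move is \emph{initiated} at $(i,x)$ and has \emph{length} $r$. Local maxima initiate downward moves in the symmetric way. Moves which would leave $\Omega$ are cancelled. A move of length one is a \emph{flip}. For $k=1$ and no walls this is the exclusion process on a segment.

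If $\xi\le\zeta$ are distinct, choose among the points where $\xi_i(x)<\zeta_i(x)$ one which minimizes $\xi_i(x)-2i$. Then $\xi$ can be flipped upwards at that point. It follows that comparable configurations are joined by a monotone sequence of flips, and that any two elements of $\Omega$ are joined by at most $V$ flips.

The rates are symmetric, so the uniform measure $\mu$ on $\Omega$ is reversible. We write $\cL$ for the generator, $P_t$ for the semigroup, $\cE(f,g)=-\mu(f\cL g)$ for the Dirichlet form, and $p_t(\xi,\zeta)=P_t(\xi,\zeta)/\mu(\zeta)$ for the heat kernel. The total variation, separation and uniform distances are
\[
d(t):=\max_\xi\|P_t(\xi,\cdot)-\mu\|_{TV},\quad s(t):=1-\min_{\xi,\zeta}p_t(\xi,\zeta),\quad d_\infty(t):=\max_{\xi,\zeta}|p_t(\xi,\zeta)-1|.
\]
The first times at which they are at most $\gep$ are denoted by $\Tm(\gep)$, $\Ts(\gep)$ and $T_\infty(\gep)$. A sequence of chains has \emph{cutoff} if $\Tm(\gep)/\Tm(1-\gep)\to1$ for every $\gep\in(0,1)$. We use throughout
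\[
\lambda:=2\big(1-\cos(\pi/N)\big)\in[4N^{-2},\pi^2N^{-2}],\qquad \varphi(x):=\sin(\pi x/N),
\]
and $\Delta g(x):=g(x+1)+g(x-1)-2g(x)$, so that $\Delta\varphi=-\lambda\varphi$.

\medskip

Let us recall what is known. For the exclusion process, the logarithmic Sobolev constant was found to be of diffusive order by Yau \cite{Yau} and by Lee and Yau \cite{LeeYau}. Lacoin proved cutoff on the segment \cite{Lac1}, and then identified the window \cite{Lac2} and the profile \cite{Lac3} on the circle. Tori of higher dimension have recently been treated by Chen \cite{Chen} and by Hermon, Kozma and Salez \cite{HKS}.

For tilings, polynomial mixing was proved in \cite{LRS}. Wilson \cite{Wil} showed that the spectral gap is at least $\lambda$, and that the mixing time is at most of order $\lambda^{-1}\log V$. For the regular hexagon of side $\ell$ he placed it between $\frac12\lambda^{-1}\log\ell$ and $3\lambda^{-1}\log\ell$, and he conjectured the exact thresholds in total variation and in separation. The hydrodynamic limit was studied by Laslier and Toninelli \cite{LT1}. For the slower dynamics which only uses flips, bounds of the form $L^{2+o(1)}$ are known for almost planar boundary conditions \cite{CMT}, for smooth limit shapes \cite{LT2} and for the hexagon \cite{AT}. Cutoff for a two-dimensional surface was proved for the Gaussian free field by Ganguly and Gheissari \cite{GG}.

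\subsection{The main results}

For $g:\Omega\to\mathbb R$, let $\lip g$ be the largest value of $|g(\xi')-g(\xi)|$ over all flips $\xi\to\xi'$. Our first result says that the semigroup contracts this seminorm in logarithmic coordinates, and that it brings it down from infinity in a diffusive time.

\begin{theorem}\label{harnack}
In every domain, for every $f>0$ and $t\ge0$,
\begin{equation}\label{main}
\lip{\log P_{5L^2+t}f}\le\tfrac12\,e^{-\lambda t}\min\big(\lip{\log f},\,L^{-1}\big).
\end{equation}
In particular, for all $\xi,\zeta\in\Omega$,
\begin{equation}\label{kernel}
\lip{\log p_{5L^2+t}(\xi,\cdot)}\le \frac{e^{-\lambda t}}{2L},\qquad |\log p_{5L^2+t}(\xi,\zeta)|\le\frac M2\,e^{-\lambda t}.
\end{equation}
\end{theorem}

The number of degrees of freedom does not appear in \eqref{main}. This distinguishes it from the Li--Yau inequalities on manifolds \cite{LY} and on graphs \cite{BHL}, whose constants grow with the dimension. To our knowledge the estimate is new even for the exclusion process.

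Our second result extends the inequality of \cite{Yau,LeeYau} from the segment to surfaces. We write $\Ent(f)=\mu(f\log f)-\mu(f)\log\mu(f)$.

\begin{theorem}\label{lsi}
In every domain, if $1<p<q$ and $t\ge 0$ satisfy $q-1\le3e^{2\lambda t}(p-1)$, then
\begin{equation}\label{hyper}
\|P_{5L^2+t}\|_{L^p(\mu)\to L^q(\mu)}=1 .
\end{equation}
Moreover, for every $f:\Omega\to\mathbb R$,
\begin{equation}\label{logsob}
\Ent(f^2)\le20\,L^2\,\cE(f,f).
\end{equation}
\end{theorem}

When there are no walls, $\lambda$ is an eigenvalue of $-\cL$. Hence the rate $2\lambda$ in \eqref{hyper} cannot be improved, and neither can the order $L^2$ in \eqref{logsob} when $R=O(N)$.

In the presence of walls no eigenfunction is known, and we have no formula for the mixing time. We can nevertheless bound the time it takes for $d(t)$ to drop from $1-\gep$ to $\gep$. In what follows $C$ and $c$ denote positive universal constants, and $C_\gep$ depends on $\gep$ only.

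\begin{theorem}\label{window}
In every domain, for $\gep\in(0,1)$,
\begin{equation}\label{upper}
\max\big(2\Tm(\gep),\Ts(\gep),T_\infty(\gep)\big)\le\lambda^{-1}\log(1+M)+C_\gep L^2,
\end{equation}
and for $\gep\in(0,1/2)$,
\begin{equation}\label{win}
\Tm(\gep)-\Tm(1-\gep)\le CL^2\big(\gep^{-1}+\log k\big).
\end{equation}
In particular, cutoff holds along every sequence of domains for which the ratio $\Tm(1/4)/(L^2\log(k+1))$ tends to infinity.
\end{theorem}

Without walls the bound \eqref{upper} is sharp, and the window is diffusive for every number of paths.

\begin{theorem}\label{skew}
If there are no walls, then for $\gep\in(0,1)$ each of the three quantities
\[
2\Tm(\gep),\qquad\Ts(\gep),\qquad T_\infty(\gep)
\]
differs from $\lambda^{-1}\log M$ by at most $C_\gep L^2$. Along a sequence with $R=O(N)$, cutoff holds if and only if $M\to\infty$. In that case the window is exactly of order $N^2$: for every $u\in\mathbb R$,
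\begin{equation}\label{optimal}
0<\liminf d\big(\tfrac1{2\lambda}\log M+uN^2\big)\le\limsup d\big(\tfrac1{2\lambda}\log M+uN^2\big)<1 .
\end{equation}
\end{theorem}

\begin{rem}
For one path with $j\le N/2$ up-steps, $M$ is of order $j$, and we recover the cutoff times of \cite{Lac1} with a window $N^2$. For the regular hexagon $M$ is of order $\ell^2$. Wilson's discrete chain performs $2k(N-1)\sim4\ell^2$ steps per unit of our time, and in his units Theorem \ref{skew} reads $\frac{16}{\pi^2}\ell^4\log\ell$ in total variation and $\frac{32}{\pi^2}\ell^4\log\ell$ in separation. These are the values predicted in \cite[Table 1]{Wil}.
\end{rem}

\begin{rem}
The bound \eqref{win} gives cutoff for $k=L^{o(1)}$ paths between arbitrary walls, as soon as the mixing time is of order $L^2\log L$. It gives no information when $k$ is a power of $L$. We do not prove cutoff in that regime in the presence of walls, and we make no claim about the dynamics which only uses flips.
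\end{rem}

\subsection{The methods used in dimension one}

The proof on the segment \cite{Lac1} uses the FKG and censoring inequalities. The proof on the circle \cite{Lac2} has two steps. Liggett's comparison with independent walks shows that the fluctuations of the height function have their equilibrium size at the cutoff time. Two height functions are then coupled, and the area between them is shown to vanish in a further time of order $N^2$. A related area argument is used in \cite{CLL}.

Both steps are hard to carry out for surfaces. There is no comparison with independent walks. Moreover, the area argument requires a supply of flippable corners, and a tiling typically has large frozen regions whose shape depends on the boundary.

\subsection{The approach for surfaces}

Our starting point is that the dynamics acts on the function
\[
G_\beta(\xi)=\prod_{i,x}\big(\beta_x-\xi_i(x)\big)
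\]
as if the paths did not interact. Indeed, raising a tower of length $r$ based at height $y$ in column $x$ multiplies $G_\beta$ by $1-r/(\beta_x-y)$, and the factor $r$ cancels the rate $1/r$. We regard $\beta$ as an additional path, the \emph{barrier}, which repels the others. A maximum principle shows that monotonicity of $P_tf/G_\beta$ is preserved, provided that the barrier does not rise too fast.

The comparison is only imposed on moves located below the barrier. If the barrier starts at the bottom of the domain, nothing is therefore required of $f$. It crosses the domain in a time of order $L^2$, after which $1/(\beta-R)$ may follow the heat equation. This gives Theorem \ref{harnack}.

The other ingredients have antecedents. The eigenfunction used for the lower bound is Wilson's \cite{Wil}. The idea of applying a Lipschitz contraction to the optimizer of a functional inequality is taken from Caputo, M\"unch and Salez \cite{CMS}, who used it for entropy contraction. The proof of \eqref{win} adapts the entropic method of Salez \cite{Sal} and Pedrotti and Salez \cite{PS}, which assumes non-negative curvature. We have no such assumption here. Instead, we use Theorem \ref{harnack} to obtain a gradient commutation in the spirit of Bakry and \'Emery \cite{BE} along regular solutions, and we control the variance conditionally on the starting point.

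\subsection{Organization of the paper}

Section \ref{sec:lower} contains the lower bounds. In Section \ref{sec:upper} we state two propositions and deduce the four theorems from them. Section \ref{sec:grad} computes how the generator commutes with discrete gradients. The barrier argument is given in Section \ref{sec:barrier}, and the variance estimate in Section \ref{sec:var}.

\section{Lower bounds on the mixing time}\label{sec:lower}

\subsection{The statement}

In this section there are no walls.

\begin{proposition}\label{lower}
For every $t\ge0$,
\[
d(t)\ge\frac1{1+40M^{-1}e^{2\lambda t}},\qquad p_t(\vee,\wedge)\le\exp\Big(-\frac M{15}\,e^{-\lambda t}\Big).
\]
\end{proposition}

\subsection{The first Fourier coefficient}

Let $\bar\xi_i$ be the affine function with the same endpoints as the path $i$, and set
\[
\Phi(\xi):=\sum_{i=1}^k\sum_{x=1}^{N-1}\varphi(x)\big(\xi_i(x)-\bar\xi_i(x)\big).
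\]
Bounding the variance of $\Phi$ through the longest possible tower would lose a power of $L$. We use instead an identity for the squares of the heights.

\begin{lemma}\label{fourier}
We have $\cL\Phi=-\lambda\Phi$ and $\Phi(\wedge)\ge V/5$. For every $t\ge0$, the variance of $\Phi$ under $P_t(\wedge,\cdot)$ is at most $2R\,\Phi(\wedge)$, and the same holds under $\mu$.
\end{lemma}

\begin{proof}
The quantity $\Delta\xi_i(x)$ equals $1$ at a local minimum, $-1$ at a local maximum, and $0$ otherwise. A move of length $r$ changes $\sum_i\xi_i(x)$ by $\pm r$ and occurs at rate $1/r$. Hence $\cL\sum_i\xi_i(x)=\sum_i\Delta\xi_i(x)$, and summation by parts gives $\cL\Phi=-\lambda\Phi$.

If the path $i$ has $u_i$ up-steps, then $V=\sum_iu_i(N-u_i)$, and $\wedge_i$ has at most one corner, a local maximum at $u_i$. Thus
\[
\Phi(\wedge)=\lambda^{-1}\sum_i\sin(\pi u_i/N)\ge\frac{N^2}{\pi^2}\sum_i\frac{2u_i(N-u_i)}{N^2}\ge\frac V5 .
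\]

Let $\gamma_x(\xi)$ be the sum of the lengths of the moves available in column $x$. A move initiated at height $y$ changes $\sum_i\xi_i(x)^2$ by $\pm2yr+r^2$. Therefore, with
\[
W:=\sum_{i,x}\varphi(x)\xi_i(x)^2,\qquad D:=2\sum_{i,x}\varphi(x)\xi_i(x)\Delta\xi_i(x),\qquad \gamma:=\sum_x\varphi(x)\gamma_x,
\]
we have $\cL W=D+\gamma$. Since $2\xi_i\Delta\xi_i=\Delta(\xi_i^2)-\frac12$, summation by parts shows that $D+\lambda W$ is constant on $\Xi$. Hence
\[
\gamma=(\cL+\lambda)\big(W-W(\wedge)\big)-D(\wedge).
\]
All heights lie in $[0,R]$, so $W\le W(\wedge)$ and $0\le-D(\wedge)\le2R\lambda\Phi(\wedge)$.

The bracket of $\Phi$ grows at rate $\sum_x\varphi(x)^2\gamma_x\le\gamma$. The variance at time $t$ is thus at most
\[
\int_0^te^{-\lambda(t-s)}P_s\gamma(\wedge)\dd s\le P_tW(\wedge)-W(\wedge)-\lambda^{-1}D(\wedge)\le2R\,\Phi(\wedge).
\]
The bound under $\mu$ follows by letting $t\to\infty$.
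\end{proof}

For the separation distance we need a gradient estimate in the direction opposite to Theorem \ref{harnack}. It is proved in Section \ref{sec:reverse}.

\begin{lemma}\label{reverse}
With $a:=e^{-\lambda t}/(3L)$, the function $e^{a\Phi}\,p_t(\vee,\cdot)$ is non-increasing on $\Xi$.
\end{lemma}

\subsection{Proof of Proposition \ref{lower}}

If the means of a function under two probability measures differ by $m$, and its variances are $\sigma_1^2$ and $\sigma_2^2$, then the total variation distance is at least $m^2/(m^2+2\sigma_1^2+2\sigma_2^2)$; see \cite[Section 7.3]{LPW}. We apply this to $\Phi$, with $m=e^{-\lambda t}\Phi(\wedge)$, and the first bound follows from Lemma \ref{fourier}.

By Lemma \ref{reverse}, $p_t(\vee,\wedge)\,e^{a(\Phi(\wedge)-\Phi(\zeta))}\le p_t(\vee,\zeta)$ for all $\zeta$. Integrating against $\mu$, and using Jensen's inequality with $\mu(\Phi)=0$, we get $p_t(\vee,\wedge)\le e^{-a\Phi(\wedge)}$. This gives the second bound.\qed

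\section{Upper bounds}\label{sec:upper}

\subsection{Decomposition of the proof}

An \emph{edge} is a pair $e=(\xi,\xi')$ of elements of $\Omega$ such that $\xi\to\xi'$ is an upward move. We write $\xi_e=\xi$ for its lower end, $x_e$ for its column, $r_e$ for its length, and $y_e$ for the height at which it is initiated. Thus the move empties the site $y_e$ and fills the site $y_e+r_e$. We set
\[
\nabla_ef:=\frac{f(\xi')-f(\xi)}{r_e},\qquad\text{so that}\qquad\cE(f,g)=\frac1{|\Omega|}\sum_er_e\,\nabla_ef\,\nabla_eg .
\]
The upper bounds rest on the following two statements, valid in every domain.

\begin{proposition}\label{onesided}
Let $f>0$, let $(\xi,\xi')$ be an edge of length one, and let $t\ge N^2$.
\begin{itemize}
\item[(i)] We have $\log P_{4L^2+t}f(\xi)-\log P_{4L^2+t}f(\xi')\le2L^{-1}e^{-\lambda t}$.
\item[(ii)] If $\lip{\log f}\le(2L)^{-1}$, then $\log P_tf(\xi)-\log P_tf(\xi')\le4e^{-\lambda t}\lip{\log f}$.
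\end{itemize}
\end{proposition}

\begin{proposition}\label{variance}
There is a universal $\delta\in(0,1)$ with the following property. Let $f>0$ be such that $f_t:=P_tf$ satisfies $\lip{\log f_t}\le\delta L^{-1}k^{-3/2}$ for all $t\ge0$. Then for every $g$ and every $T\ge0$,
\[
\mu\Big(f\,\big[P_T(g^2)-(P_Tg)^2\big]\Big)\le\frac C{\lambda|\Omega|}\sum_er_e\,f_T(\xi_e)\,(\nabla_eg)^2 .
\]
\end{proposition}

\subsection{Proof of Theorem \ref{harnack}}

The reflection $\xi_i\mapsto R-\xi_{k+1-i}$ reverses the order, commutes with the dynamics, and maps $\Omega$ to a domain with the same $N$ and $R$. So the bounds of Proposition \ref{onesided} hold in absolute value. Since $\lambda L^2\ge4$, part (i) gives
\[
\lip{\log P_{5L^2+t}f}\le2e^{-4}L^{-1}e^{-\lambda t}\le(4L)^{-1}e^{-\lambda t}.
\]
This proves \eqref{main} when $\lip{\log f}>(2L)^{-1}$. In the remaining case \eqref{main} follows from (ii).

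Letting $f$ tend to the indicator of $\xi$ gives the first part of \eqref{kernel}. The oscillation of $\log p_{5L^2+t}(\xi,\cdot)$ is then at most $Ve^{-\lambda t}/(2L)$. The second part follows because $p_{5L^2+t}(\xi,\cdot)$ has mean one.\qed

\subsection{Proof of Theorem \ref{lsi}}

Write $P=P_{5L^2+t}$. Let $f\ge0$ maximize $\|Pf\|_q$ under the constraint $\|f\|_p=1$, and set $g=(Pf)^{q-1}>0$. For every $h$ with $\|h\|_p=1$, H\"older's inequality gives
\[
\mu(h\,Pg)=\mu(g\,Ph)\le\|g\|_{q/(q-1)}\|Pf\|_q=\mu(f\,Pg).
\]
By the equality case in H\"older's inequality, $f^{p-1}$ is proportional to $Pg$. In particular $f>0$. Using \eqref{main} twice,
\[
(p-1)\lip{\log f}\le\tfrac12e^{-\lambda t}(q-1)\lip{\log Pf}\le\tfrac14e^{-2\lambda t}(q-1)\lip{\log f}.
\]
Under our assumption this forces $f$ to be constant, and \eqref{hyper} follows.

The passage to \eqref{logsob} is the classical one, see \cite{DSC}. With $t_0=5L^2$ we have $\|P_{t_0}\|_{2\to4}=1$, and $P_{iu}$ is unitary on $L^2(\mu)$ for real $u$. By Stein's interpolation theorem, $\|P_{ut_0}\|_{2\to4/(2-u)}\le1$ for $u\in[0,1]$. Differentiating at $u=0$ gives $\Ent(f^2)\le4t_0\,\cE(f,f)$ for $f>0$. The general case follows by continuity and from $\cE(|f|,|f|)\le\cE(f,f)$.\qed

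\subsection{Proof of Theorem \ref{window}}

By reversibility, $\|p_t(\xi,\cdot)\|_2^2=p_{2t}(\xi,\xi)$, so that $4d(t)^2\le d_\infty(2t)$. Also $s(t)\le d_\infty(t)$. Thus \eqref{upper} follows from \eqref{kernel}.

We turn to \eqref{win}. Fix $\xi_0\in\Omega$ and set
\[
t_1:=5L^2+\lambda^{-1}\log(k^{3/2}/\delta),\qquad f_t:=p_{t_1+t}(\xi_0,\cdot),\qquad E(t):=\Ent(f_t).
\]
By \eqref{kernel}, the function $f_0$ satisfies the assumption of Proposition \ref{variance}. Take $T\ge\Tm(1-\gep)$, and set $g:=\log f_T$ and $\sigma^2:=P_T(g^2)-(P_Tg)^2$. Since $g$ varies by at most one along any edge, $f_T(\xi_e)(\nabla_eg)^2\le2\nabla_ef_T\,\nabla_eg$. Hence
\begin{equation}\label{condvar}
\mu(f_0\,\sigma^2)\le C\lambda^{-1}\cE(f_T,\log f_T)=-C\lambda^{-1}E'(T).
\end{equation}

Let $B:=\{g\le\log(2/\gep)\}$. By Markov's inequality $\mu(B)\ge1-\gep/2$. Since $d(T)\le1-\gep$, we have $P_T(\xi,B)\ge\gep/2$ for \emph{every} $\xi$. Chebyshev's inequality then gives
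\[
P_Tg(\xi)\le\log(2/\gep)+\sigma(\xi)\sqrt{2/\gep}.
\]
We integrate against $f_0\mu$. The left-hand side becomes $E(T)$, and \eqref{condvar} yields
\[
E'(T)\le-c\,\gep\lambda\,\big(E(T)-\log(2/\gep)\big)_+^2\qquad\text{for all }T\ge\Tm(1-\gep).
\]
Consequently $E\le1+\log(2/\gep)$ at time $\Tm(1-\gep)+(c\gep\lambda)^{-1}$.

By \eqref{logsob} and the inequality $\cE(f,\log f)\ge4\cE(\sqrt f,\sqrt f)$, we also have $E'\le-E/(5L^2)$. After a further time $CL^2\log(1/\gep)$ the entropy is below $2\gep^2$, and Pinsker's inequality bounds the total variation distance by $\gep$. Adding these times to $t_1$ gives \eqref{win}.\qed

\subsection{Proof of Theorem \ref{skew}}

Without walls $V\ge N-1$, so that $\lambda^{-1}\log(1+M^{-1})\le L^2$. The estimates on the three mixing times follow from \eqref{upper}, Proposition \ref{lower} and $s(t)\le d_\infty(t)$.

Assume that $R=O(N)$. If $M\to\infty$, these estimates give cutoff. If $M$ is bounded along a subsequence, then $\Tm(1/2)=O(\lambda^{-1})$ along it. As $\lambda$ is an eigenvalue, $\Tm(\gep)\ge\lambda^{-1}\log(1/(2\gep))$, and there is no cutoff.

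The lower bound in \eqref{optimal} is given by Proposition \ref{lower}. For the upper bound, let $h=p_t(\xi,\cdot)$. By the Cauchy--Schwarz inequality,
\[
1=\mu(h)^2\le\mu\big(\min(h,1)\big)\,\mu\big(h\max(h,1)\big)\le\big(1-\|P_t(\xi,\cdot)-\mu\|_{TV}\big)\big(1+p_{2t}(\xi,\xi)\big).
\]
At the times considered, $p_{2t}(\xi,\xi)$ is bounded by \eqref{kernel}.\qed

\section{The gradient of the semigroup}\label{sec:grad}

\subsection{The neighbors of an edge}

Fix an edge $e=(\xi,\xi')$ with column $x$, height $y$ and length $r$, and let $J$ be the set of the $r$ paths in its tower. We sort the moves available from $\xi$ or from $\xi'$ into three classes.

\smallskip
\emph{Collinear moves.} Consider the maximal family of consecutive paths which contains $J$, and whose members have a corner at $x$ and occupy consecutive sites in the columns $x\pm1$. In column $x$ these paths occupy all but one site of an interval, and the vacancy may be anywhere in this interval. Displacing it, with everything else fixed, produces a totally ordered family of at most $k+1$ configurations $(\zeta_p)$, which we call the \emph{line} of $e$. We index it so that the vacancy of $\zeta_p$ is at height $z_0-p$. The elements of the line which belong to $\Omega$ correspond to an interval of values of $p$. The moves initiated in column $x$ by the paths of the family are exactly the transitions $\zeta_p\to\zeta_q$, at rate $1/|q-p|$.

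We say that an edge $e'\ne e$ of this line is \emph{collinear} to $e$ if it has the same lower end or the same upper end as $e$. In that case we set
\[
c(e,e'):=\frac{\min(r,r_{e'})}{r\,|r-r_{e'}|}.
\]

\smallskip
\emph{Adjacent moves.} These are the moves initiated at $(j,x\pm1)$, where $j\in J$ and $x\pm1\notin\{0,N\}$. According to the next step of the path $j$, exactly one of two cases occurs. Either the path has a local minimum at this point in $\xi'$ and no corner in $\xi$, or it has a local maximum in $\xi$ and no corner in $\xi'$. Unless the move is cancelled, we get in the first case an edge $e'$ with lower end $\xi'$, which is said to be of \emph{up type}. In the second case we get an edge with upper end $\xi$, of \emph{down type}.

Let $\cA(e)$ be the set of these edges, and put $c(e,e'):=1/r$ for $e'\in\cA(e)$. There are at most $r$ of them on each side of $x$. If there are no walls, there are exactly $r$ in each of the columns $x\pm1$ other than $0$ and $N$.

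\smallskip
\emph{Parallel moves.} Any other move is available from $\xi$ if and only if it is available from $\xi'$, and it has the same tower in both cases. It leads to a pair $e'=(\zeta,\zeta')$ which is an edge with the same column, height and length as $e$. We call $e'$ \emph{parallel} to $e$, and we let $c(e,e')$ be the rate of the move.

\smallskip
For all other pairs we set $c(e,e')=0$. These rates satisfy
\begin{equation}\label{sym}
r_e\,c(e,e')=r_{e'}\,c(e',e).
\end{equation}
This is immediate for collinear and parallel edges. For adjacent ones we must check that the relation is symmetric. Let $e'\in\cA(e)$ be of up type. The paths of $J$ occupy consecutive sites in the column of $e'$, so the tower of $e'$ contains the highest path of $J$. This path initiates the move $\xi'\to\xi$. Hence $e\in\cA(e')$, with down type. The other case follows by reflection.

For a function $u$ on edges, we define
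\[
\cK^0u(e):=\sum_{e'\notin\cA(e)}c(e,e')\big(u(e')-u(e)\big),\qquad
\cK u(e):=\cK^0u(e)-2u(e)+\frac1r\sum_{e'\in\cA(e)}u(e').
\]
The operator $\cK$ generates a Markov chain on edges with jump rates $c$, killed at rate $2-|\cA(e)|/r\ge0$.

\subsection{Two commutation identities}

Given $\beta\in\mathbb R$, set
\begin{equation}\label{defH}
\begin{split}
H^\beta_ef&:=\frac{(\beta-y)f(\xi')-(\beta-y-r)f(\xi)}r\\
&=f(\xi)+(\beta-y)\nabla_ef=f(\xi')+(\beta-y-r)\nabla_ef .
\end{split}
\end{equation}
When the barrier lies above all the paths, $H^{\beta_x}_ef$ has the sign of the increment of $f/G_\beta$ along $e$. For $e'\in\cA(e)$, let $z(e'):=y$ if $e'$ is of up type and $z(e'):=y+r$ if it is of down type.

\begin{lemma}\label{commute}
For every $f$ and every $\beta$,
\begin{equation}\label{one}
\nabla_e\cL f=\cK(\nabla f)(e),
\end{equation}
and
\begin{equation}\label{two}
\begin{split}
H^\beta_e\cL f={}&\cK^0(H^\beta f)(e)-2H_e^\beta f+\frac1r\Big(f(\xi)+f(\xi')+2\sum_{\xi<\zeta<\xi'}f(\zeta)\Big)\\
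&+\frac1r\sum_{e'\in\cA(e)}\big(\beta-z(e')\big)\nabla_{e'}f .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
A parallel move contributes $c(e,e')(\nabla_{e'}f-\nabla_ef)$ to $\nabla_e\cL f$, and it contributes $c(e,e')(H^\beta_{e'}f-H^\beta_ef)$ to $H_e^\beta\cL f$. An adjacent edge of up type contributes $\nabla_{e'}f$ to $\cL f(\xi')$. One of down type contributes $-\nabla_{e'}f$ to $\cL f(\xi)$. This accounts for the sums over $\cA(e)$.

It remains to consider the line. Write $e=(\zeta_p,\zeta_q)$, $f_n=f(\zeta_n)$, and $[p,q]=(f_q-f_p)/(q-p)$. The collinear moves act by
\[
\cL_0f_p=\sum_{n\ne p}\operatorname{sgn}(n-p)\,[p,n].
\]
We compute the contribution of each $n$ to $(\cL_0f_q-\cL_0f_p)/r$. For $n>q$ it is
\[
\frac{[q,n]-[p,n]}r=\frac{[p,n]-[p,q]}{n-q},
\]
and for $n<p$ it is, symmetrically, $([n,q]-[p,q])/(p-n)$. For $p<n<q$, put $\alpha=n-p$ and $\alpha'=q-n$. Since $r[p,q]=\alpha[p,n]+\alpha'[n,q]$, the contribution is
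\[
-\frac{[p,n]+[n,q]}r=\frac{\alpha}{r\alpha'}\big([p,n]-[p,q]\big)+\frac{\alpha'}{r\alpha}\big([n,q]-[p,q]\big)-\frac2r[p,q].
\]
Finally $n=p$ and $n=q$ together give $-\frac2r[p,q]$. The total is the collinear part of $\cK^0(\nabla f)(e)$, minus $2\nabla_ef$. This proves \eqref{one}.

Now let $\tilde f_n:=(\beta-z_0+n)f_n$. On the edges of the line, $H^\beta f=\nabla\tilde f$. Moreover
\[
(\beta-z_0+p)\,\cL_0f_p=\cL_0\tilde f_p-\sum_n\operatorname{sgn}(n-p)f_n .
\]
We take the difference quotient between $p$ and $q$. The previous computation applies to the first term on the right. The second term gives $\frac1r(f_p+f_q+2\sum_{p<n<q}f_n)$. This proves \eqref{two}.
\end{proof}

\section{The moving barrier}\label{sec:barrier}

\subsection{The maximum principle}

A \emph{barrier} is a function $t\mapsto(\beta_x(t))_{1\le x\le N-1}$ which is continuous for $t\ge0$ and differentiable for $t>0$. We write $H_ef$ for $H^{\beta_{x_e}}_ef$.

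Let $e=(\xi,\xi')$ be a flip, that is, an edge of length one, in column $x$. Set
\[
m:=y_e+\tfrac12\in[\tfrac12,R-\tfrac12],\qquad b:=\beta_x-m,\qquad b_\pm:=\beta_{x\pm1}-m,
\]
with the convention $b_\pm=+\infty$ if $x\pm1\in\{0,N\}$. Then
\[
H_ef=(b+\tfrac12)f(\xi')-(b-\tfrac12)f(\xi).
\]
We say that $e$ is \emph{active} if $b>\frac12$, and in that case we define
\begin{equation}\label{defQ}
Q_e:=\frac{2b-\dot\beta_x}{b^2-1/4}-\frac1{b_-}-\frac1{b_+}.
\end{equation}

\begin{lemma}\label{maxprinciple}
Let $f>0$ and $f_t:=P_tf$.
\begin{itemize}
\item[(i)] Assume that, at all positive times, every active flip satisfies $b_\pm>0$ and $Q_e>0$. If $H_ef_t>0$ for all active flips at time $0$, then the same is true at all times.
\item[(ii)] Assume that there are no walls, that $\beta_x>R$ for all $x$ at all times, and that $Q_e<0$ for every flip at all positive times. If $H_ef_t<0$ for all flips at time $0$, then the same is true at all times.
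\end{itemize}
\end{lemma}

\begin{proof}
(i) For each flip consider $f_t(\xi')-\rho_e(t)f_t(\xi)$, where $\rho_e=(b-\frac12)/(b+\frac12)$ if $e$ is active and $\rho_e=0$ otherwise. These functions are continuous and are positive at time $0$. Suppose that one of them vanishes, and consider the first time at which this happens. The corresponding flip $e$ is active, because $f_t>0$. At that time $H_ef_t=0$ and $\frac{\dd}{\dd t}H_ef_t\le0$, while $H_{e'}f_t\ge0$ for all active flips $e'$. We drop the index $t$.

We first note that
\begin{equation}\label{long}
H_{e'}f\ge0\quad\text{for every edge $e'$ such that }y_{e'}<\beta_{x_{e'}} .
\end{equation}
If $\beta_{x_{e'}}>y_{e'}+r_{e'}$, then $H_{e'}f$ is the average of $Hf$ over the flips of the line which lie between the ends of $e'$, and these are all active. Otherwise \eqref{long} is clear from the first expression in \eqref{defH}.

Set $F:=(b+\frac12)f(\xi')=(b-\frac12)f(\xi)>0$, so that
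\[
f(\xi)+f(\xi')=\frac{2bF}{b^2-1/4},\qquad\nabla_ef=-\frac F{b^2-1/4}.
\]
We apply \eqref{two} with $\beta=\beta_x$. The edges which are parallel or collinear to $e$ lie in column $x$ and have height at most $y_e$. By \eqref{long}, the term involving $\cK^0$ is non-negative.

On each side there is at most one adjacent edge $e'$. If it is of up type, its lower end is $\xi'$ and $y_{e'}=m$. So \eqref{long} reads $f(\xi')+b_\pm\nabla_{e'}f\ge0$, and its contribution to \eqref{two} is
\[
(b+\tfrac12)\nabla_{e'}f\ge-F/b_\pm .
\]
If it is of down type, its upper end is $\xi$ and $y_{e'}+r_{e'}=m$. So \eqref{long} reads $f(\xi)+b_\pm\nabla_{e'}f\ge0$, and its contribution is
\[
(b-\tfrac12)\nabla_{e'}f\ge-F/b_\pm .
\]
If there is no such edge the contribution is $0\ge-F/b_\pm$. Altogether
\[
\frac{\dd}{\dd t}H_ef=H_e\cL f+\dot\beta_x\nabla_ef\ge F\,Q_e>0,
\]
which is a contradiction.

(ii) Here all flips are active. At the first time when some $H_ef_t$ vanishes, we have $H_{e'}f_t\le0$ for all flips, and hence for all edges. There is exactly one adjacent edge on each side where $b_\pm<\infty$. All the inequalities above are therefore reversed, and $\frac{\dd}{\dd t}H_ef\le FQ_e<0$. This is again a contradiction.
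\end{proof}

It will be convenient to write $\vartheta_z:=1/(\beta_z-m)$, with $\vartheta_0=\vartheta_N=0$. Then
\begin{equation}\label{Qtheta}
Q_e=\frac{2\vartheta_x+\dot\vartheta_x}{1-\vartheta_x^2/4}-\vartheta_{x-1}-\vartheta_{x+1}.
\end{equation}

\subsection{Proof of Proposition \ref{onesided}}

We use two barriers in succession.

\smallskip
\emph{Crossing the domain.} Take $\beta_x(t)=\sqrt t$ for all $x$. No flip is active at time $0$. For an active flip we have $b_\pm\ge b$ and $b<\sqrt t$, so that
\[
Q_e\ge\frac{2b-\dot\beta_x}{b^2-1/4}-\frac2b=\frac1{b^2-1/4}\Big(\frac1{2b}-\frac1{2\sqrt t}\Big)>0 .
\]
Lemma \ref{maxprinciple} applies to any positive function. We use it at time $(R+L)^2\le4L^2$, starting from $P_{4L^2-(R+L)^2}f$. This gives
\begin{equation}\label{crossed}
H_e^{R+L}P_{4L^2}f>0\quad\text{for every flip }e.
\end{equation}

\smallskip
\emph{Moving away from the domain.} Let $S_t$ solve $\partial_tS=\Delta S$ on $\{1,\dots,N-1\}$, with $S_t(0)=S_t(N)=0$ and $S_0\equiv1$ in the interior. Given $\theta^0>0$, take
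\[
\theta_x(t):=\theta^0S_t(x),\qquad\beta_x(t):=R+1/\theta_x(t).
\]
All flips are active and $b_\pm>0$. We have $\vartheta_z=\psi(\theta_z)$, where $\psi(\theta)=\theta/(1+(R-m)\theta)$ is increasing and strictly concave. By concavity, $\dot\vartheta_x=\psi'(\theta_x)\Delta\theta_x\ge\Delta\vartheta_x$. Thus
\[
2\vartheta_x+\dot\vartheta_x\ge\vartheta_{x-1}+\vartheta_{x+1}.
\]
The left-hand side is also at least $2(\psi(\theta_x)-\theta_x\psi'(\theta_x))>0$. By \eqref{Qtheta}, $Q_e>0$.

Consequently, if $h>0$ satisfies $H_e^{R+1/\theta^0}h>0$ for every flip, then $H_eP_th>0$ for every flip at all times. Since $b-\frac12\ge1/\theta_x$, we obtain for $t\ge N^2$
\begin{equation}\label{away}
\log P_th(\xi)-\log P_th(\xi')\le\log\Big(1+\frac1{b-1/2}\Big)\le\theta_x(t)\le2\theta^0e^{-\lambda t},
\end{equation}
where the last step is Lemma \ref{heat}.

\smallskip
Part (i) follows from \eqref{crossed} and \eqref{away}, with $h=P_{4L^2}f$ and $\theta^0=1/L$.

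For part (ii), let $\eta:=\lip{\log f}$, which we may assume to be positive, and take $h=f$ and $\theta^0=2\eta$. At time $0$ we have $b+\frac12\le R+(2\eta)^{-1}\le\eta^{-1}$. Hence
\[
\frac{b-1/2}{b+1/2}\le1-\eta<e^{-\eta}\le\frac{f(\xi')}{f(\xi)} .
\]
So \eqref{away} applies and gives the result.\qed

\subsection{Proof of Lemma \ref{reverse}}\label{sec:reverse}

Let $a(t)$ solve $\dot a=-\lambda a-5a^3$ with $a(0)=1/(2L)$. Explicitly,
\[
a(t)^{-2}=(4L^2+5/\lambda)e^{2\lambda t}-5/\lambda\le9L^2e^{2\lambda t}.
\]
Take $\theta_x:=a(t)\varphi(x)$ and $\beta_x:=1/\theta_x\ge2L$. Now $\vartheta_z=\psi(\theta_z)$ with $\psi(\theta)=\theta/(1-m\theta)$. On $[0,1/(2L)]$ this function is convex and satisfies $\psi'\ge1$ and $\psi(\theta)\le2\theta$. Therefore
\[
\Delta\vartheta_x-\dot\vartheta_x\ge\psi'(\theta_x)(\Delta\theta_x-\dot\theta_x)\ge5a^3\varphi(x),
\]
while, as $\varphi(x-1)+\varphi(x+1)\le2\varphi(x)$,
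\[
\tfrac14\vartheta_x^2(\vartheta_{x-1}+\vartheta_{x+1})\le4\theta_x^3\le4a^3\varphi(x).
\]
By \eqref{Qtheta}, these two inequalities give $Q_e<0$.

For small $\eta>0$, the function $f(\xi)=\eta^{\sum_{i,x}(\xi_i(x)-\vee_i(x))}$ satisfies $H_ef<0$ for all flips at time $0$. We apply part (ii) of Lemma \ref{maxprinciple} and let $\eta\to0$, so that $f$ tends to the indicator of $\vee$. Since $b+\frac12\le1/\theta_x$, this yields for every flip in column $x$
\[
p_t(\vee,\xi')\le\frac{b-1/2}{b+1/2}\,p_t(\vee,\xi)\le e^{-a(t)\varphi(x)}p_t(\vee,\xi).
\]
As $\Phi(\xi')-\Phi(\xi)=\varphi(x)$ and $a(t)\ge e^{-\lambda t}/(3L)$, the lemma follows.\qed

\section{Proof of Proposition \ref{variance}}\label{sec:var}

By \eqref{one}, gradients evolve under the semigroup $K_t:=e^{t\cK}$. We need to know that $K_t$ transports the weight $e\mapsto f_s(\xi_e)$ to something comparable to $e\mapsto f_{s+t}(\xi_e)$. This weight solves the equation $\partial_t=\cK$ only up to an error of order $\lip{\log f_t}$, which is far too large over a time $L^2$. We remove the first order error by using $H^0f$ as the weight, and we absorb what is left by a concave correction.

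\subsection{A supersolution on edges}

Set $\theta:=\delta L^{-1}k^{-3/2}$ and
\[
A_e:=\nabla_ef_t,\qquad H_e:=H^0_ef_t,\qquad v_e:=A_e/H_e,\qquad W_t(e):=H_e\Big(1-\frac{v_e^2}{32\theta^2}\Big).
\]
Since $r_e\le k$, we have $|A_e|\le2\theta f_t(\xi_e)$. Since $0\le y_e\le L$, we have for small $\delta$
\begin{equation}\label{sizes}
\tfrac12f_t(\xi_e)\le H_e\le2f_t(\xi_e),\qquad|v_e|\le4\theta,\qquad\tfrac14f_t(\xi_e)\le W_t(e)\le2f_t(\xi_e).
\end{equation}

\begin{lemma}\label{super}
If $\delta$ is small enough, then $(\partial_t-\cK)W_t\ge-\frac\lambda2W_t$.
\end{lemma}

\begin{proof}
Fix $e=(\xi,\xi')$, with height $y$ and length $r$, and write $f$ for $f_t$. We denote by $\sum^*$ a sum over the edges $e'$ which are collinear or adjacent to $e$. There are at most $2k$ collinear edges, each with rate at most one, so $\sum^*c(e,e')\le4k$.

\smallskip
\emph{Step 1.} We claim that
\begin{equation}\label{error}
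(\partial_t-\cK)H_e\ge-2k\sum\nolimits^*c(e,e')\,|A_{e'}-A_e| .
\end{equation}
We use \eqref{two} with $\beta=0$. For $1\le l<r$, let $e_l$ be the collinear edge of length $l$ with lower end $\xi$. Then $c(e,e_l)=l/(r(r-l))$, and
\begin{equation}\label{inside}
\begin{split}
\frac1r\Big(f(\xi)+f(\xi')+2\sum_{\xi<\zeta<\xi'}f(\zeta)\Big)={}&f(\xi)+f(\xi')\\
&+\sum_{l=1}^{r-1}2(r-l)\,c(e,e_l)(A_{e_l}-A_e).
\end{split}
\end{equation}

Next let $e'\in\cA(e)$. It is initiated at height $y+j+\frac12$ for some $j\in\{0,\dots,r-1\}$, and each value of $j$ occurs at most twice. Set
\[
\bar f_j:=f(\xi')-(j+\tfrac12)A_e=f(\xi)+(r-j-\tfrac12)A_e .
\]
These numbers are positive, and $\frac2r\sum_j\bar f_j=f(\xi)+f(\xi')$. By \eqref{defH},
\[
-z(e')A_{e'}=H_{e'}-\bar f_j+\alpha\,(A_{e'}-A_e),
\]
where $\alpha=j+\frac12$ for the up type and $\alpha=-(r-j-\frac12)$ for the down type. In both cases $|\alpha|\le k$.

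When we insert these formulas in \eqref{two}, the terms $H_{e'}$ complete $\cK H_e$. The terms $-\bar f_j/r$ add up to at least $-f(\xi)-f(\xi')$, and so are compensated by \eqref{inside}. What remains gives \eqref{error}.

\smallskip
\emph{Step 2.} The function $(A,H)\mapsto A^2/H$ is homogeneous of degree one, and
\[
\frac{A_{e'}^2}{H_{e'}}-\frac{A_e^2}{H_e}=2v_e(A_{e'}-A_e)-v_e^2(H_{e'}-H_e)+H_{e'}(v_{e'}-v_e)^2 .
\]
Since $(\partial_t-\cK)A=0$ by \eqref{one}, it follows that
\begin{equation}\label{concave}
\begin{split}
(\partial_t-\cK)W_t(e)={}&\Big(1+\frac{v_e^2}{32\theta^2}\Big)(\partial_t-\cK)H_e\\
&+\frac1{32\theta^2}\sum_{e'}c(e,e')H_{e'}(v_{e'}-v_e)^2 .
\end{split}
\end{equation}

Let $e'$ be collinear or adjacent to $e$. Its ends are within $2k$ flips of $\xi$, and $|y_{e'}-y|\le k$. Writing $H_e=f(\xi_e)-y_eA_e$, we get
\[
|H_{e'}-H_e|\le Ck\theta f(\xi)+L|A_{e'}-A_e| .
\]
Moreover $A_{e'}-A_e=H_{e'}(v_{e'}-v_e)+v_e(H_{e'}-H_e)$, and $L|v_e|\le\frac12$ for small $\delta$. Hence
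\[
|A_{e'}-A_e|\le2H_{e'}|v_{e'}-v_e|+Ck\theta^2f(\xi).
\]
We combine this with \eqref{error} and \eqref{concave}, in which the prefactor is between $1$ and $\frac32$. We obtain
\[
(\partial_t-\cK)W_t(e)\ge\sum\nolimits^*c(e,e')\Big[H_{e'}\Big(\frac{(v_{e'}-v_e)^2}{32\theta^2}-6k|v_{e'}-v_e|\Big)-Ck^2\theta^2f(\xi)\Big].
\]
Each bracket is at least $-Ck^2\theta^2f(\xi)$. By \eqref{sizes}, the sum is therefore at least
\[
-Ck^3\theta^2W_t(e)=-C\delta^2L^{-2}W_t(e).
\]
Since $\lambda\ge4L^{-2}$, the lemma follows.
\end{proof}

\subsection{Conclusion}

The semigroup $K_t$ preserves positivity, so Lemma \ref{super} gives
\begin{equation}\label{transport}
K_{T-s}W_s\le e^{\lambda(T-s)/2}\,W_T\qquad\text{for }0\le s\le T .
\end{equation}
An edge $e$ has at most $r_e$ adjacent edges on each side. Hence $u_t(e):=S_t(x_e)$ satisfies $\partial_tu\ge\cK u$, and Lemma \ref{heat} yields $K_t1\le Ce^{-\lambda t}$. By \eqref{one} and the Cauchy--Schwarz inequality,
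\[
(\nabla P_tg)^2=(K_t\nabla g)^2\le Ce^{-\lambda t}K_t\big((\nabla g)^2\big).
\]
By \eqref{sym}, $K_t$ is self-adjoint for the weights $r_e$. Together with \eqref{transport} and \eqref{sizes}, this gives
\begin{equation}\label{bochner}
\sum_er_e\,f_s(\xi_e)(\nabla_eP_{T-s}g)^2\le Ce^{-\lambda(T-s)/2}\sum_er_e\,f_T(\xi_e)(\nabla_eg)^2 .
\end{equation}

Finally, let $\Gamma(h):=\cL(h^2)-2h\cL h$. Differentiating $P_s((P_{T-s}g)^2)$ in $s$, we find
\[
\mu\Big(f\,\big[P_T(g^2)-(P_Tg)^2\big]\Big)=\int_0^T\mu\big(f_s\,\Gamma(P_{T-s}g)\big)\dd s .
\]
The integrand equals
\[
\frac1{|\Omega|}\sum_{e=(\xi,\xi')}r_e\big(f_s(\xi)+f_s(\xi')\big)(\nabla_eP_{T-s}g)^2 .
\]
Since $f_s(\xi')\le Cf_s(\xi)$, integrating \eqref{bochner} over $s$ proves Proposition \ref{variance}.\qed

\appendix

\section{An estimate for the discrete heat equation}

\begin{lemma}\label{heat}
We have $S_t(x)\le2e^{-\lambda t}$ for $t\ge N^2$, and $S_t(x)\le Ce^{-\lambda t}$ for all $t\ge0$.
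\end{lemma}

\begin{proof}
Expanding the initial condition in the basis of sines gives
\[
S_t(x)=\sum_{\substack{1\le j<N\\ j\text{ odd}}}\frac2N\cot\Big(\frac{j\pi}{2N}\Big)\,e^{-\lambda_jt}\sin\Big(\frac{j\pi x}N\Big),\qquad\lambda_j:=4\sin^2\Big(\frac{j\pi}{2N}\Big).
\]
The coefficients $\frac2N\cot(\frac{j\pi}{2N})$ lie in $[0,4/\pi]$. Also $\lambda_1=\lambda\le\pi^2N^{-2}$ and $\lambda_j\ge4j^2N^{-2}$. Hence for $t\ge N^2$,
\[
S_t(x)\le\frac4\pi e^{-\lambda t}\Big(1+\sum_{j\ge3}e^{\pi^2-4j^2}\Big)\le2e^{-\lambda t}.
\]
For $t\le N^2$ we use $S_t\le1\le e^{\pi^2}e^{-\lambda t}$.
\end{proof}

\end{document}
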